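\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=24mm]{geometry}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{tw}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\io}{\int_\Omega}
\newcommand{\ddt}{\frac{d}{dt}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Em}{E_{\rm m}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator*{\esssup}{ess\,sup}
\let\epsilon\varepsilon
\let\phi\varphi

\begin{document}
\title{\bf Global regularity and time-asymptotics\\ of a heated metal body in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
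We study three-dimensional thermoelasticity with linear stress, the full nonlinear thermal coupling, constant heat conductivity and no viscosity. The heat capacity is that of a metal, namely a bounded function plus $\gamma\theta$, where $\gamma>0$ may be arbitrarily small. The body is either periodic and arbitrarily anisotropic, or isotropic and enclosed by sliding walls. For initial data of any size, we prove that a unique regular solution exists for all times and that the temperature stays between two positive constants. The temperature converges to a constant determined by the energy, and the motion converges to a free vibration that does not interact with heat. In an isotropic body the convergence is exponential. In almost every anisotropic crystal no vibration survives. Although the energy is supercritical, we find a functional containing one more derivative whose growth can be bounded by the entropy production.
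\end{abstract}

\noindent{\bf Keywords}: 3D thermoelasticity, large data, global regularity, time-independent estimates, convergence to equilibrium

\medskip
\noindent\emph{Mathematics Subject Classification (2020): 35B40, 35B65, 35Q74, 74F05}

\section{Introduction}

This paper concerns a three-dimensional elastic body which conducts heat and has no mechanical damping. Its displacement $u:(0,\infty)\times\Omega\to\R^3$ and its absolute temperature $\theta>0$ solve
\begin{equation}\label{eq}
\begin{cases}
u_{tt}+Lu=B\nabla\theta&\textrm{in }(0,\infty)\times\Omega,\\
c(\theta)\theta_t-\Delta\theta=\theta\,B:\nabla u_t&\textrm{in }(0,\infty)\times\Omega,\\
u(0,\cdot)=u_0,\ u_t(0,\cdot)=v_0,\ \theta(0,\cdot)=\theta_0.
\end{cases}
\end{equation}
Here $L$ is the elasticity operator, and the constant symmetric matrix $B$ describes thermal expansion. We work in either of the following settings.
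\begin{itemize}
\item[(P)] \emph{A periodic crystal.} $\Omega$ is a flat three-dimensional torus, $B$ is arbitrary and $Lu=-\dv(\mathbb A\nabla u)$. The constant tensor $\mathbb A$ satisfies $\mathbb A_{ijkl}=\mathbb A_{jikl}=\mathbb A_{klij}$, and the matrix $A(\xi)_{ik}:=\sum_{j,l}\mathbb A_{ijkl}\xi_j\xi_l$ is positive definite for $\xi\ne0$. We put $V=H^1(\Omega;\R^3)$ and $W=H^2(\Omega;\R^3)$.
\item[(S)] \emph{An isotropic body with insulated sliding walls.} $\Omega\subset\R^3$ is a smooth bounded domain with outer normal $\nu$, $B=\mu I$, and $L=-a\nabla\dv+a'\curl\curl$ with $a,a'>0$. On $\partial\Omega$ we require $u\cdot\nu=0$, $\curl u\times\nu=0$ and $\partial_\nu\theta=0$. We put $V=\{u\in H^1: u\cdot\nu=0\}$ and $W=\{u\in H^2\cap V:\curl u\times\nu=0\}$.
\end{itemize}
The heat capacity is assumed to have the form
\begin{equation}\label{cap}
c(\theta)=b(\theta)+\gamma\theta,\qquad \gamma>0,\quad b\in C^1([0,\infty)),\quad 0\le b\le M,\quad (1+\theta)|b'(\theta)|\le M
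\end{equation}
for some $M>0$. This is the textbook law for a metal \cite{AM}: $b$ is the contribution of the lattice (Dulong--Petit, Einstein or Debye), and $\gamma\theta$ is that of the electrons. The case $b=0$ corresponds to a free energy quadratic in $\theta$. Condition \eqref{cap} also allows $c\equiv1$ up to any prescribed temperature. The thermal energy and entropy are
\[
e(\theta):=\int_0^\theta c(z)\,dz,\qquad s(\theta):=\int_1^\theta\frac{c(z)}z\,dz.
\]

Dafermos \cite{Daf} showed that solutions of linear thermoelasticity approach isothermal vibrations. The classical nonlinear theory, started by Slemrod \cite{Sl} and presented in \cite{JR}, deals with short times or small data; see \cite{XZ} for a recent small-data result. If the stress is nonlinear in the strain, large solutions may break down \cite{DH,HM}.

For a string with linear stress and $c\equiv1$, Bies and Cie\'slak proved global regularity for all data \cite{BC}, and then convergence to a flat, uniformly heated state \cite{BC2}. The latter paper is our starting point. An exponential rate was obtained in \cite{CJS}, and rough data were treated in \cite{W1}. These works raise the question of whether heat conduction alone can also keep a three-dimensional body regular and bring it to equilibrium.

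In three dimensions, for $c\equiv1$, regularity and convergence are known for small data, on the torus \cite{BCFLMT} and in setting (S) with $\Omega$ convex \cite{Bies}. For large data there are weak solutions with a defect measure \cite{CMT}. The large-data regularity theorems known to us all have an additional term in the momentum equation. Paw{\l}ow and Zaj\k{a}czkowski use Kelvin--Voigt viscosity, with $c(\theta)$ proportional to $\theta$ in \cite{PZ} and with a nonlinear heat capacity in \cite{PZ2}; see also \cite{W2} for generalized solutions of the viscous problem. Ma and Guo \cite{MG} add $-\Delta u_{tt}$, so that the energy itself controls $\nabla u_t$.

We answer the question for \eqref{eq}--\eqref{cap}, with no smallness, symmetry or additional term. Let $0=\lambda_0<\lambda_1\le\dots$ be the eigenvalues of $-\Delta$ (with the Neumann condition in (S)), and let $\phi_j$ be real orthonormal eigenfunctions. Denote by $\Pi$ the orthogonal projection of $L^2(\Omega;\R^3)$ onto the closed span of the fields
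\[
B\nabla\phi_j,\quad LB\nabla\phi_j,\quad L^2B\nabla\phi_j,\qquad j\ge1.
\]
Then $\Pi u$ is the part of the motion which interacts with heat. Our main results are the following two theorems.

\begin{tw}\label{main1}
Assume \eqref{cap} and either {\rm(P)} or {\rm(S)}. Let $u_0\in W$, $v_0\in V$ and $\theta_0\in H^1\cap L^\infty$ with $\essinf\theta_0>0$. Then \eqref{eq} has a unique global solution in the sense of Definition \ref{soldef}. There are constants $0<\theta_*<\theta^*<\infty$ such that
\[
\theta_*\le\theta\le\theta^*\ \textrm{ a.e. in }(0,\infty)\times\Omega,\qquad
\sup_{t\ge0}\big(\|\Pi u\|_{H^2}+\|\Pi u_t\|_{H^1}+\|\theta\|_{H^1}\big)<\infty.
\]
The remainder $u^f:=u-\Pi u$ satisfies $u^f_{tt}+Lu^f=0$ and $B:\nabla u^f=0$. In setting {\rm(P)}, if $b$ and the data are $C^\infty$, then so is the solution.
\end{tw}

\begin{tw}\label{main2}
For the solution from Theorem \ref{main1}, as $t\to\infty$,
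\[
u-u^f\to0\ \textrm{ in }H^1,\qquad u_t-u^f_t\to0\ \textrm{ in }L^2,\qquad\theta\to\theta_\infty\ \textrm{ in }L^2,
\]
where the constant $\theta_\infty$ is given by
\[
|\Omega|\,e(\theta_\infty)=E_0:=\frac12\io|\Pi v_0|^2+\frac12\io L\Pi u_0\cdot\Pi u_0+\io e(\theta_0).
\]
\begin{itemize}
\item[(a)] Let $L=-a\nabla\dv+a'\curl\curl$ and $B=\mu I$ with $\mu\ne0$. Then $\Pi$ is the Helmholtz projection onto gradients, and for some $K,\alpha>0$
\[
\|u-u^f\|_{H^2}+\|u_t-u_t^f\|_{H^1}+\|\theta-\theta_\infty\|_{H^1}\le K\exp(-\alpha t),\qquad t\ge0.
\]
\item[(b)] In setting {\rm(P)}, fix an invertible $B$. For Lebesgue almost every $\mathbb A$ and all initial data, $u^f$ is the rigid translation $|\Omega|^{-1}\io(u_0+tv_0)$.
\end{itemize}
\end{tw}

Thus a generic crystal behaves like the heated string: all its vibrational energy turns into heat. In an isotropic body only the shear waves persist. The theorems do not cover $\gamma=0$ or a clamped boundary, and our bounds degenerate as $\gamma\to0$. However, Theorem \ref{main2} does apply to every global solution with $c\equiv1$ whose temperature is bounded, because $c$ can be changed above that bound.

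We now describe the proof. In \cite{BC2} the temperature is bounded first, using only the energy. Scaling shows the obstacle to doing so here. For $b=0$ the equations are invariant under $(u,\theta)\mapsto(u,\lambda\theta)(\lambda t,\lambda x)$, which in three dimensions multiplies the energy by $\lambda^{-1}$. The energy is therefore supercritical, and we have to estimate derivatives before the temperature.

This is done in Section \ref{higher}. We keep the mechanical part of the functional from \cite{BC,BCFLMT}, but replace the Fisher information by $\gamma\io|\nabla\theta|^2$, as in the linear theory. The resulting functional $\F$ is nonincreasing for the nonlinear system when $b=0$. For general $b$, a correction of $\F$ leaves only an error of lower order. The second law of thermodynamics bounds the time integral of this error by $C(1+\sup\F)^{1/2}$, which closes the estimate for data of any size. In Section \ref{bounds} we deduce the two-sided bounds of the temperature. Section \ref{exist} proves Theorem \ref{main1}, and Section \ref{infinity} proves Theorem \ref{main2}.

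\section{Preliminaries}

Here we fix the notion of solution, decompose the displacement into modes, and record the balance laws. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2$, and $\bar f$ for the mean of $f$. The space $H^2_N$ is $H^2(\Omega)$ in (P), and $\{f\in H^2:\partial_\nu f=0\}$ in (S). Throughout,
\[
q:=B:\nabla u_t,\qquad\tau:=\log\theta.
\]
Note that $\io q=0$. Constants $C$ depend only on $\Omega$, the material, an upper bound of $E_0$ and a lower bound of $\io s(\theta_0)$. Constants $K$ may depend on the initial data in other ways too. Unless stated otherwise, neither depends on time or on the approximation index.

\begin{defi}\label{soldef}
A pair $(u,\theta)$ with $\theta>0$ is a solution of \eqref{eq} if, for every $T>0$,
\begin{gather}
u\in L^\infty(0,T;W)\cap W^{1,\infty}(0,T;V)\cap W^{2,\infty}(0,T;L^2),\nonumber\\
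\theta\in L^2(0,T;H^2_N)\cap H^1(0,T;L^2),\qquad\theta,\ 1/\theta\in L^\infty((0,T)\times\Omega),\label{reg}
\end{gather}
the equations hold almost everywhere, and the initial values are attained. In particular, $\theta\in C([0,\infty);H^1)$.
\end{defi}

The operator $L$ is self-adjoint and nonnegative, with domain $W$ and form domain $V$. The graph norms are equivalent to the $H^2$ and $H^1$ norms (for (S) this follows from the div--curl estimates in \cite{ABDG}). For $j\ge1$ put
\[
d_j:=B\nabla\phi_j,\qquad Y_j:=\operatorname{span}\{d_j,Ld_j,L^2d_j\}.
\]
In (S) we have $Ld_j=a\lambda_jd_j$. In (P) we take for $\phi_j$ the normalized functions $\cos(\xi\cdot x)$ and $\sin(\xi\cdot x)$, with $\xi$ in the dual lattice. Then $\nabla\phi_j=\xi\phi_j^\sharp$, where the functions $\phi_j^\sharp$ are again orthonormal, and $L$ acts on $\R^3\phi_j^\sharp\supset Y_j$ as the matrix $A(\xi)$. Hence, in both settings, the spaces $Y_j$ are mutually orthogonal and $L$-invariant, and
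\begin{equation}\label{spec}
\dim Y_j\le3,\qquad C^{-1}\lambda_j\le L|_{Y_j}\le C\lambda_j,\qquad\|d_j\|^2\le C\lambda_j.
\end{equation}
In particular, $\Pi$ commutes with $L$. Let $w_j(t)$ be the projection of $u(t)$ onto $Y_j$, and let $\hat\theta_j:=\langle\theta,\phi_j\rangle$. We have $B\nabla\theta=\sum_j\hat\theta_jd_j$ and $\langle B:\nabla u,\phi_j\rangle=-\langle w_j,d_j\rangle$. Therefore $u^f$ solves the free elastic equation and $B:\nabla u^f=0$, while
\begin{equation}\label{modes}
w_j''+Lw_j=\hat\theta_jd_j,\qquad q=-\sum_j\langle w_j',d_j\rangle\phi_j.
\end{equation}
The free equation has a unique solution with the regularity required in Definition \ref{soldef}. So \emph{from now on we assume that $u=\Pi u$}.

We use the half-Galerkin approximation of \cite{CMT}.

\begin{defi}\label{apdef}
An approximate solution of order $n$ on $[0,T]$ consists of $u=w_1+\dots+w_n$, with $w_j\in C^2([0,T];Y_j)$, and of $\theta>0$ satisfying \eqref{reg}. We require \eqref{modes} for $j\le n$ and the heat equation in \eqref{eq}. The initial values are $\theta_0$ and the projections of $u_0,v_0$ onto $Y_1\oplus\dots\oplus Y_n$.
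\end{defi}

Let $\Em:=\frac12\|u_t\|^2+\frac12\langle Lu,u\rangle$. For a constant $r>0$ let
\[
R(\theta,r):=e(\theta)-e(r)-r\big(s(\theta)-s(r)\big)=\int_r^\theta(z-r)\frac{c(z)}z\,dz\ \ge\ \frac\gamma2(\theta-r)^2.
\]

\begin{prop}\label{laws}
For solutions and for approximate solutions, $\Em+\io e(\theta)$ is constant in time, and
\begin{gather}
s(\theta)_t=\Delta\tau+|\nabla\tau|^2+q,\label{ent}\\
\ddt\io s(\theta)=\|\nabla\tau\|^2,\qquad\ddt\Big(\Em+\io R(\theta,r)\Big)=-r\|\nabla\tau\|^2,\label{second}\\
\Em(t)+\|\theta(t)\|+\|s(\theta(t))\|_1+\int_0^t\|\nabla\tau\|^2\le C.\label{basic}
\end{gather}
\end{prop}
\begin{proof}
By \eqref{modes}, $\Em'=-\io\theta q$, while the heat equation gives $\ddt\io e(\theta)=\io\theta q$. Dividing the heat equation by $\theta$, we get \eqref{ent}, and \eqref{second} follows by integration. The conserved energy is at most $E_0$. Since $e(\theta)\ge\gamma\theta^2/2$, $s(\theta)\le C\theta$ and $\io s(\theta)\ge\io s(\theta_0)$, we obtain \eqref{basic}.
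\end{proof}

We shall use the elliptic estimate $\|f-\bar f\|_{H^2}\le C\|\Delta f\|$ for $f\in H^2_N$, and the three-dimensional Sobolev--Poincar\'e and Agmon inequalities
\begin{equation}\label{agmon}
\|f-\bar f\|\le C\|\nabla f\|_{6/5},\qquad
\|f\|_\infty\le C\|f\|_{H^1}^{1/2}\|f\|_{H^2}^{1/2}\le C\|f\|^{1/4}\|f\|_{H^2}^{3/4}.
\end{equation}
We also need a variant of an inequality of Lions and Villani \cite{LV}.

\begin{lem}\label{beta}
Let $\beta(z):=\int_0^zb$. If $0\le f\in H^2_N$, then $\beta(f)\in H^2_N$ and $\|\Delta\beta(f)\|\le C\|\Delta f\|$.
\end{lem}
\begin{proof}
The function $g:=|\nabla f|^2/(1+f)$ belongs to $W^{1,3/2}$. Integration by parts gives
\[
\io g^2=\io g\,\Delta f+2\io\frac{\nabla^2f\,\nabla f\cdot\nabla f}{1+f}\le C\|g\|\,\|\nabla^2f\|,
\]
so $\|g\|\le C\|\Delta f\|$. It remains to note that $|\nabla^2\beta(f)|\le M|\nabla^2f|+Mg$ by \eqref{cap}.
\end{proof}

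\section{Time-independent estimates for derivatives}\label{higher}

This section contains the main estimate. It uses no quantitative pointwise bound of the temperature. We consider an approximate solution of order $n$ on $[0,T]$, and all sums over $j$ run from $1$ to $n$. Put
\begin{gather*}
\F:=\frac12\sum_j\lambda_j\big(\|w_j'\|^2+\langle Lw_j,w_j\rangle\big)+\frac\gamma2\|\nabla\theta\|^2,\qquad\F_*:=\max_{[0,T]}\F,\\
P:=\gamma\theta_t-q,\qquad\D:=\io\theta P^2+\gamma\io b(\theta)\theta_t^2.
\end{gather*}
By \eqref{spec}, $\F$ is equivalent to $\|u_t\|_{H^1}^2+\|u\|_{H^2}^2+\|\nabla\theta\|^2$. In particular, $\|q\|^2\le C\F$.

\begin{lem}\label{identity}
For almost every $t$,
\[
\ddt\Big(\F-\io\beta(\theta)q\Big)+\D=-\io\beta(\theta)q_t.
\]
\end{lem}
\begin{proof}
By \eqref{modes},
\[
\F'=\sum_j\lambda_j\hat\theta_j\langle d_j,w_j'\rangle-\gamma\io\theta_t\Delta\theta=\io(q-\gamma\theta_t)\Delta\theta=-\io P\Delta\theta.
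\]
In view of \eqref{cap}, the heat equation reads
\begin{equation}\label{split}
\Delta\theta=\theta P+b(\theta)\theta_t.
\end{equation}
Hence $\F'=-\io\theta P^2-\io b(\theta)\theta_t(\gamma\theta_t-q)=-\D+\io\beta(\theta)_t\,q$, which is the claim.
\end{proof}

To treat the right-hand side, we introduce for $k\in\mathbb Z$ the functions
\[
m_k:=\sum_j\lambda_j^{-k}\langle L^kw_j,d_j\rangle\phi_j,\qquad
\Phi_k:=\sum_j\lambda_j^{-k-1}\langle L^kw_j',d_j\rangle\phi_j.
\]
They have mean zero, and \eqref{modes} gives
\begin{equation}\label{chain}
\partial_tm_k=-\Delta\Phi_k,\qquad\partial_t\Phi_k=-m_{k+1}+f_k,\qquad q=\Delta\Phi_0,
\end{equation}
where $f_k:=\sum_j\lambda_j^{-k-1}\langle L^kd_j,d_j\rangle\hat\theta_j\phi_j$. Set
\[
N^2:=\sum_{k=0}^2\big(\|m_k\|^2+\|\nabla\Phi_k\|^2\big),\qquad Z:=N+\|\theta-\bar\theta\|.
\]
By \eqref{spec} and \eqref{basic}, we have $N^2\le C\Em$ and $Z\le C$.

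On $Y_j$, the operator $L/\lambda_j$ is annihilated by a monic cubic polynomial with roots in $[C^{-1},C]$. So each integer power of $L/\lambda_j$ is a combination of the powers $0,1,2$, with coefficients bounded independently of $j$. We only need $|k|\le5$, and for these indices we get
\begin{equation}\label{mom}
\|m_k\|+\|\nabla\Phi_k\|\le CN,\qquad\|f_k\|\le C\|\theta-\bar\theta\|,\qquad\|\Phi_k\|_\infty\le C\F^{1/4}.
\end{equation}
The last bound follows from \eqref{agmon}, since $\|\nabla\Phi_k\|\le C$ and $\|\Delta\Phi_k\|^2\le C\F$.

\begin{lem}\label{diffin}
For almost every $t$,
\begin{equation}\label{dif}
\ddt\Big(\F-\io\beta(\theta)q\Big)+\frac12\D\le CZ^2.
\end{equation}
\end{lem}
\begin{proof}
By \eqref{chain}, $q_t=\Delta(f_0-m_1)$. So Lemma \ref{beta} and \eqref{mom} give
\[
\Big|\io\beta(\theta)q_t\Big|\le C\|\Delta\theta\|Z.
\]
From \eqref{split}, \eqref{agmon} and $\|\theta\|\le C$ we obtain
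\begin{equation}\label{lap}
\|\Delta\theta\|^2\le C(1+\|\theta\|_\infty)\D\le C\big(1+\|\Delta\theta\|^{3/4}\big)\D.
\end{equation}
Thus $\|\Delta\theta\|\le C(\D^{1/2}+\D^{4/5})$. By Young's inequality, the right-hand side in Lemma \ref{identity} is at most $\frac12\D+C(Z^2+Z^5)$. We conclude using $Z\le C$.
\end{proof}

Next, we bound the time integral of $Z^2$ by the entropy production. The entropy equation sees only $\Phi_0$. We reach the other components through \eqref{chain}, in the spirit of the Kalman rank arguments for partially dissipative systems \cite{BZ}. The role of cyclic subspaces such as $Y_j$ in linear anisotropic thermoelasticity is known from \cite{Wirth}.

\begin{lem}\label{obs}
Let $\Gamma:=N^2+\min\{\F^{1/4},\,N\|s(\theta)-\overline{s(\theta)}\|\}$. For $0\le t_1\le t_2\le T$,
\[
\int_{t_1}^{t_2}Z^2\le C\Big(\Gamma(t_1)+\Gamma(t_2)+(1+\F_*)^{1/2}\int_{t_1}^{t_2}\|\nabla\tau\|^2\Big).
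\]
\end{lem}
\begin{proof}
Write $s=s(\theta)$ and $\rho:=\|\theta-\bar\theta\|+\|s-\bar s\|+\|\nabla\tau\|$. We have $\nabla\theta=\theta\nabla\tau$, $\nabla s=c(\theta)\nabla\tau$ and $\|\theta\|_3\le\|\theta\|^{1/2}\|\theta\|_6^{1/2}$. So the first inequality in \eqref{agmon} yields
\begin{equation}\label{rho}
\rho\le C(1+\|\theta\|_3)\|\nabla\tau\|\le C(1+\F_*)^{1/4}\|\nabla\tau\|.
\end{equation}
Consider the quantities
\[
I_{k,l}:=\int_{t_1}^{t_2}\langle\nabla\Phi_k,\nabla\Phi_l\rangle,\qquad J_{k,l}:=\int_{t_1}^{t_2}\langle m_k,m_l\rangle,
\]
which are symmetric in $k,l$. We write $\simeq$ for equality up to an error of size at most
\[
C\Big(N^2(t_1)+N^2(t_2)+\int_{t_1}^{t_2}N\rho\Big).
\]
By \eqref{chain},
\[
\ddt\langle m_k,\Phi_l\rangle=\langle\nabla\Phi_k,\nabla\Phi_l\rangle-\langle m_k,m_{l+1}\rangle+\langle m_k,f_l\rangle,
\]
so $I_{k,l}\simeq J_{k,l+1}$. By symmetry, $J_{k,l+1}\simeq I_{k-1,l+1}$ as well. Iterating, we find $I_{k,k}\simeq I_{0,2k}$ and $J_{k,k}\simeq I_{0,2k-1}$ for $k=0,1,2$. Therefore
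\begin{equation}\label{red}
\int_{t_1}^{t_2}N^2\simeq\sum_{l=-1}^4I_{0,l}.
\end{equation}
Since $q=\Delta\Phi_0$, testing \eqref{ent} with $\Phi_l$ gives
\[
I_{0,l}=-\Big[\langle s,\Phi_l\rangle\Big]_{t_1}^{t_2}
+\int_{t_1}^{t_2}\Big(\langle s-\bar s,\partial_t\Phi_l\rangle-\langle\nabla\tau,\nabla\Phi_l\rangle+\io|\nabla\tau|^2\Phi_l\Big).
\]
Here $|\langle s,\Phi_l\rangle|\le\min\{\|s\|_1\|\Phi_l\|_\infty,\ \|s-\bar s\|\,\|\Phi_l\|\}\le C\Gamma$, by \eqref{basic} and \eqref{mom}. By \eqref{chain} and \eqref{mom}, the integrand is at most $C(N\rho+\rho^2+\F_*^{1/4}\|\nabla\tau\|^2)$. We insert this into \eqref{red}, absorb $N\rho$ by Young's inequality, and use \eqref{rho} and $Z\le N+\rho$.
\end{proof}

\begin{tw}\label{apriori}
Every approximate solution satisfies
\begin{equation}\label{Fbound}
\F(t)+\frac12\int_0^t\D\le\F(0)+C\big(1+\F(0)\big)^{1/2}\le K,\qquad0\le t\le T.
\end{equation}
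\end{tw}
\begin{proof}
Lemma \ref{obs} and \eqref{basic} give $\int_0^TZ^2\le C(1+\F_*)^{1/2}$. Since $\io q=0$, we also have
\begin{equation}\label{cross}
\Big|\io\beta(\theta)q\Big|\le C\|\theta-\bar\theta\|\,\F^{1/2}\le C\F^{1/2}.
\end{equation}
Integration of \eqref{dif} now yields
\[
\F(t)+\frac12\int_0^t\D\le\F(0)+C(1+\F_*)^{1/2}.
\]
Taking the maximum over $t$, we get $\F_*\le2\F(0)+C$, and the first inequality in \eqref{Fbound} follows. Finally, $\F(0)$ is bounded independently of $n$, because $u_0\in W$, $v_0\in V$ and $\theta_0\in H^1$.
\end{proof}

\section{Time-independent bounds of the temperature}\label{bounds}

We now know that $\|q(t)\|\le K$, and we turn this into pointwise bounds by De Giorgi's truncation method. When $c(0)=0$, as in Debye's law, the entropy stays finite at absolute zero. In that case, a separate argument is needed to show that the cold region is small.

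We shall use the following elementary observation twice.
\begin{itemize}
\item[($*$)] Let $y$ be absolutely continuous and $y(0)\le y^*$. If $y(t)\le y^*$ for almost every $t$ at which $y'(t)\ge0$, then $y\le y^*$ everywhere.
\end{itemize}
Indeed, $y$ is decreasing on each component of $\{y>y^*\}$, so this set is empty.

\begin{lem}\label{cold}
For every $\epsilon>0$ there is $r>0$, independent of $n$ and $T$, such that each approximate solution satisfies $|\{\theta(t)<r\}|\le\epsilon$ for all $t\in[0,T]$.
\end{lem}
\begin{proof}
If $b(0)>0$, then $s(r)\to-\infty$ as $r\to0$, and the claim follows from \eqref{basic}.

Let $b(0)=0$, and put $S(z):=s(z)-s(0)$. Then $\gamma\le S'\le\gamma+M$. We have $\io S(\theta)\ge\io S(\theta_0)>0$ and $\|S(\theta)\|\le C$. By the Cauchy--Schwarz inequality, there is $r_0>0$ such that
\begin{equation}\label{warm}
|\{S(\theta(t))\ge r_0\}|\ge1/K\qquad\textrm{for all }t.
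\end{equation}
Decreasing $r_0$, we may also assume that $S(\theta_0)\ge r_0$. For $i\ge0$ define
\[
r_i:=2^{-i}r_0,\quad\sigma_i:=S(\theta)/r_i,\quad h_i:=(1-\sigma_i)_+,\quad y_i:=\io h_i^2,\quad\alpha_i:=\max_{[0,T]}y_i.
\]
Then $y_i(0)=0$. Testing \eqref{ent} with $h_i$, we obtain
\[
-\frac{r_i}2y_i'=\int_{\{\sigma_i<1\}}\Big(\frac{\theta S'(\theta)}{r_i}+1-\sigma_i\Big)|\nabla\tau|^2+\io h_iq.
\]
The expression in parentheses is at least $\gamma/(\gamma+M)$. So, whenever $y_i'\ge0$, we have $\int_{\{\sigma_i<1\}}|\nabla\tau|^2\le K$. By \eqref{warm}, the Poincar\'e inequality in $L^1$ applies to $h_i^2$. At such times it gives
\[
y_i\le K\|\nabla(h_i^2)\|_1\le K\int_{\{\sigma_i<1\}}\sigma_i|\nabla\tau|\le K\Big(\int_{\{\sigma_i<1\}}\sigma_i^2\Big)^{1/2}.
\]
For $i\ge1$ we have $h_{i-1}\ge h_i$, and on $\{\sigma_i<1\}$
\[
h_{i-1}^2-h_i^2=\sigma_i-\tfrac34\sigma_i^2\ge\tfrac14\sigma_i^2.
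\]
Thus $y_i+y_i^2/K\le y_{i-1}\le\alpha_{i-1}$ whenever $y_i'\ge0$. By ($*$), $\alpha_i+\alpha_i^2/K\le\alpha_{i-1}$. Summing, we get $i\alpha_i^2\le K|\Omega|$. Since $|\{S(\theta)<r_i/2\}|\le4\alpha_i$, the lemma follows.
\end{proof}

\begin{tw}\label{temp}
There are $0<\theta_*<\theta^*$, independent of $n$ and $T$, such that $\theta_*\le\theta_0\le\theta^*$ and every approximate solution satisfies $\theta_*\le\theta\le\theta^*$.
\end{tw}
\begin{proof}
We prove both bounds together. For the upper one, let $r\ge\esssup\theta_0$ and $g:=(\theta-r)_+$. For the lower one, let $0<r\le\essinf\theta_0$ and $g:=(r-\theta)_+$. In either case put
\[
\omega(r):=\sup_{t\le T}|\{g(t)>0\}|,\qquad y:=\int_{\{g>0\}}\int_r^\theta c(z)(z-r)\,dz\,dx.
\]
Then $y\ge0$ and $y(0)=0$. We can make $\omega=\omega(r)$ as small as we wish, uniformly in $n$ and $T$. In the first case we take $r$ large and use \eqref{basic}. In the second we take $r$ small and use Lemma \ref{cold}. In particular, we assume $\omega\le|\Omega|/2$, so that $\|g\|_6\le C\|\nabla g\|$.

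We test the heat equation with $\pm g$. As $\theta\le r+g$ on $\{g>0\}$, H\"older's inequality gives
\[
y'\le-\|\nabla g\|^2+\io|q|(r+g)g\le-C^{-1}\|g\|_6^2+K\omega^{1/6}\|g\|_6^2+Kr\omega^{1/3}\|g\|_6.
\]
If $\omega$ is small, then $y'\ge0$ implies $\|g\|_6\le Kr\omega^{1/3}$. By \eqref{cap}, $c(z)$ is comparable to $b(0)+z$ on $(0,\infty)$. Hence, at those times,
\[
y\le Cc(r)\io\Big(g^2+\frac{g^3}r\Big)\le Kc(r)r^2\omega^{4/3}.
\]
By ($*$), the resulting bound on $y$ holds at all times.

Take $r'\in(r,2r]$ in the first case, and $r'\in[r/2,r)$ in the second. Then $\sup y\ge C^{-1}c(r)(r'-r)^2\omega(r')$, and so
\[
\omega(r')\le K\frac{r^2}{(r'-r)^2}\,\omega(r)^{4/3},
\]
with $K$ independent of the levels. We apply this to $r_i=(2-2^{-i})r_0$ and to $r_i=\frac12(1+2^{-i})r_0$, respectively. This gives $\omega(r_{i+1})\le K4^i\omega(r_i)^{4/3}$. Choose $r_0$ so that also $K\omega(r_0)^{1/3}\le1/64$. By induction, $\omega(r_i)\le64^{-i}\omega(r_0)$. Thus $\theta\le2r_0$ in the first case and $\theta\ge r_0/2$ in the second.
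\end{proof}

\section{Existence, uniqueness and smoothness}\label{exist}

With both estimates available, we can construct the solution. Since the heat equation is quasilinear, we prove uniqueness in a norm one derivative weaker than the energy norm.

\begin{proof}[Proof of Theorem \ref{main1}]
\emph{Step 1: approximate solutions exist globally.} Fix $n$ and $\delta>0$ with $\delta<\theta_*<\theta^*<1/\delta$. Let $[z]:=\min\{\max\{z,\delta\},1/\delta\}$. We couple \eqref{modes}, for $j\le n$, with
\begin{equation}\label{trunc}
c([\theta])\theta_t-\Delta\theta=[\theta]q.
\end{equation}
Project \eqref{trunc} onto the span of $\phi_0,\dots,\phi_m$, and look for $\theta$ in this span. As $c([\theta])\ge\gamma\delta$, we get a locally Lipschitz system of ordinary differential equations. Testing with $\theta_t$ and $u_t$ gives
\[
\ddt\big(\Em+\tfrac12\|\nabla\theta\|^2\big)+\frac{\gamma\delta}2\|\theta_t\|^2\le C_{n,\delta}\big(\Em+\|\nabla\theta\|^2\big).
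\]
So the solutions are global, and by the Aubin--Lions lemma we can let $m\to\infty$. We obtain a global solution of the truncated system. On bounded time intervals, $\theta_t\in L^2(L^2)$, $q$ is bounded, and $\theta\in L^2(H^2_N)$ by elliptic regularity.

Fix $0\le t_0<T$. Put $\Lambda:=\|q\|_{L^\infty((0,T)\times\Omega)}/(\gamma\delta^2)$ and $r(t):=\esssup\theta(t_0)+\Lambda(t-t_0)$. For $t_0<t<T$,
\[
\ddt\io\int_{r(t)}^\theta c([z])(z-r(t))_+\,dz\,dx\le\Big(\frac{\|q\|_\infty}\delta-\Lambda\gamma\delta\Big)\io(\theta-r(t))_+\le0.
\]
Thus $\esssup\theta$ increases at a rate of at most $\Lambda$. In the same way, $\essinf\theta$ decreases at a rate of at most $\Lambda$. As long as $\delta\le\theta\le1/\delta$, we have an approximate solution, so Theorem \ref{temp} gives $\theta_*\le\theta\le\theta^*$. It follows that the truncation never becomes active.

\emph{Step 2: passage to the limit.} Denote the approximate solutions by $(u^n,\theta^n)$. By Theorem \ref{apriori} and \eqref{modes}, the functions $u^n,u^n_t,u^n_{tt},\theta^n$ are bounded in $W,V,L^2,H^1$, respectively, uniformly in $n$ and $t$. By Theorem \ref{temp} and \eqref{lap}, $\Delta\theta^n$ is bounded in $L^2((0,\infty)\times\Omega)$. The heat equation then bounds $\theta^n_t$ in $L^2((0,T)\times\Omega)$ for every $T$.

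Along a subsequence, all these functions converge weakly or weakly-$*$. Moreover, $(u^n,u^n_t,\theta^n)$ converges in $C([0,T];H^1\times L^2\times L^2)$ for every $T$. Since $\theta^n$ is bounded and converges strongly, we can pass to the limit in $c(\theta^n)\theta^n_t$ and $\theta^nq^n$. The limit is a solution and satisfies the stated bounds.

\emph{Step 3: uniqueness.} Let $(u^1,\theta^1)$ and $(u^2,\theta^2)$ be solutions with the same data. In this step, $w_j,\theta,q$ refer to their difference, and $K$ may depend on both solutions and on a fixed $T$. Put
\[
\eta:=e(\theta^1)-e(\theta^2),\qquad\psi:=(1-\Delta)^{-1}\eta\in H^2_N,\qquad
U:=\sum_{j\ge1}\lambda_j^{-1}\big(\|w_j'\|^2+\langle Lw_j,w_j\rangle\big).
\]
Then $\langle\theta,\eta\rangle\ge\|\theta\|^2/K$ and $\|\psi\|_{H^2}\le K\|\theta\|$. By \eqref{spec} and \eqref{modes},
\[
U'\le K\|\theta\|U^{1/2},\qquad|\langle q,f\rangle|\le KU^{1/2}\|\Delta f\|\quad\textrm{for }f\in H^2_N.
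\]
We test $\eta_t=\Delta\theta+\theta^1q+\theta\,B:\nabla u^2_t$ with $\psi$. Since $\Delta\psi=\psi-\eta$ and $H^2_N$ is an algebra, we get
\[
\frac12\ddt\|\psi\|_{H^1}^2+\frac{\|\theta\|^2}K\le\|\theta\|\,\|\psi\|+KU^{1/2}\|\theta^1\|_{H^2}\|\theta\|+K\|\theta\|\,\|\psi\|_\infty.
\]
By \eqref{agmon}, $\|\psi\|_\infty\le K\|\psi\|_{H^1}^{1/2}\|\theta\|^{1/2}$. Young's inequality now gives
\[
\ddt\big(U+\|\psi\|_{H^1}^2\big)\le K\big(1+\|\theta^1\|_{H^2}^2\big)\big(U+\|\psi\|_{H^1}^2\big).
\]
The coefficient is integrable by \eqref{reg}, so the solutions coincide.

\emph{Step 4: smoothness in setting {\rm(P)}.} Let $b$ and the data be smooth. Then $u^f$ is smooth, and we return to the approximate solutions. Here constants may depend on $T$ and on the order of differentiation, but not on $n$. We have
\[
e(\theta)_t=\dv\big(c(\theta)^{-1}\nabla e(\theta)\big)+\theta q.
\]
We use the De Giorgi--Nash theorem \cite[Chapter III, \S10]{LSU}. In three dimensions, it gives a H\"older estimate for bounded solutions of uniformly parabolic equations in divergence form, with smooth initial value and source in $L^\infty(L^2)$. So the functions $\theta^n$ are uniformly H\"older continuous on $[0,T]\times\Omega$. Each $q^n$ is a trigonometric polynomial with $C^1$ coefficients. Hence each $\theta^n$ is smooth in $x$ by Schauder theory.

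Fix $k\ge2$, and put $X:=1+\|\theta\|_{H^{k+1}}$ and
\[
H:=1+\sum_j\lambda_j^k\big(\|w_j'\|^2+\langle Lw_j,w_j\rangle\big)+\sum_{|\kappa|=k-1}\|\nabla\partial^\kappa\theta\|^2.
\]
Write the heat equation as $\theta_t=f(\theta)\Delta\theta+g(\theta)q$, with $f=1/c$ and $g(z)=z/c(z)$. By equicontinuity, $\theta$ differs from a fixed mollification of itself by a function which is uniformly small. The Gagliardo--Nirenberg inequality, applied to that function, gives
\[
\|\nabla^i\theta\|_{2(k+1)/i}\le\epsilon X^{i/(k+1)}+K_\epsilon,\qquad1\le i\le k,
\]
for every $\epsilon>0$. For $|\kappa|=k-1$, the commutator $[\partial^\kappa,f(\theta)]\Delta\theta$ is a sum of products of such derivatives, of total order $k+1$, with bounded coefficients. So its $L^2$ norm is at most $\epsilon X+K_\epsilon$.

Next, $\|q\|\le K$ and $\|g(\theta)\|_{H^{k+1}}\le KX$. Therefore interpolation gives
\[
\|\partial^\kappa(g(\theta)q)\|\le K\sum_{i=0}^{k-1}\|q\|_{H^{k-1-i}}\|\nabla^ig(\theta)\|_\infty
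\le K\sum_{i=0}^{k-1}H^{\frac12\left(1-\frac i{k-1}\right)}X^{\frac i{k-1/2}}\le\epsilon X+K_\epsilon H^{1/2}.
\]
We apply $\partial^\kappa$ to the heat equation and test with $-\Delta\partial^\kappa\theta$. By \eqref{modes}, the derivative of the mechanical part of $H$ is at most $KXH^{1/2}$. For small $\epsilon$, we arrive at $H'+X^2/K\le KH$. Thus all spatial Sobolev norms are bounded on $[0,T]$, uniformly in $n$. Regularity in time follows from the equations.
\end{proof}

\section{The body and its temperature as time tends to infinity}\label{infinity}

It remains to identify the limit. The integrability of $Z^2$ shows that each coupled mode decays, and the bound on $\F$ prevents the energy from escaping to high frequencies. In the isotropic case, we obtain the rate by restarting the estimates of Section \ref{higher} at an arbitrary time.

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{obs} and Theorem \ref{apriori}, the approximate solutions satisfy $\int_0^\infty Z^2\le K$. The vectors $d_j,Ld_j,L^2d_j$ span $Y_j$, so $\|w_j\|+\|w_j'\|\le C_jN$ for every fixed $j$. Letting $n\to\infty$, we find that the solution satisfies
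\[
\int_0^\infty\big(\|w_j\|^2+\|w_j'\|^2+\|\theta-\bar\theta\|^2\big)\,dt<\infty\qquad\textrm{for every }j.
\]
The functions $w_j$ and $w_j'$ are Lipschitz on $[0,\infty)$, so they tend to zero. The modes with $j>J$ contribute at most $K/\lambda_J$ to $\Em$. Hence $\Em(t)\to0$, which gives the first two convergences.

By conservation of energy, $\io e(\theta(t))\to|\Omega|e(\theta_\infty)$. Choose $t_i\to\infty$ with $\|\theta-\bar\theta\|(t_i)\to0$. Since $\theta$ is bounded and $e$ is strictly increasing, $\theta(t_i)\to\theta_\infty$ in $L^2$. By \eqref{second}, the function $\Em+\io R(\theta,\theta_\infty)$ is nonincreasing. It tends to zero along $t_i$, because $\theta_*\le\theta\le\theta^*$. It therefore tends to zero as $t\to\infty$, and so does $\|\theta-\theta_\infty\|$.

\emph{Proof of (a).} Here $Y_j$ is spanned by $\nabla\phi_j$, which identifies $\Pi$. We work with the approximate solutions. For them,
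\begin{equation}\label{iso}
m_1=am_0,\qquad f_0=\mu^2\sum_{j=1}^n\hat\theta_j\phi_j,\qquad
\F=\frac{\|q\|^2+a\|\nabla m_0\|^2}{2\mu^2}+\frac\gamma2\|\nabla\theta\|^2.
\end{equation}
Let $0\le t\le T$. We use \eqref{second} with the constant $r=\bar\theta(t)$. The bounds on $\theta$ and the Poincar\'e inequality give
\begin{equation}\label{low}
\Em(T)+\|\theta-\bar\theta\|^2(T)+\int_t^T\|\nabla\tau\|^2\le K\F(t).
\end{equation}
Since $\Gamma\le K(\Em+\|\theta-\bar\theta\|^2)$, Lemma \ref{obs} yields $\int_t^TZ^2\le K\F(t)$. We integrate \eqref{dif} over $(t,T)$, and estimate the correction term by \eqref{cross} and \eqref{low}. This gives
\begin{equation}\label{restart}
\F(T)+\int_t^T(\D+Z^2)\le K\F(t).
\end{equation}
By \eqref{lap} and the bounds on $\theta$, we have $\|P\|^2+\|\nabla\theta\|^2+\|\Delta\theta\|^2\le K\D$. From $q=\gamma\theta_t-P$, \eqref{chain} and \eqref{iso}, we obtain
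\begin{align*}
\|q\|^2&=\gamma\ddt\langle\theta-\bar\theta,q\rangle-\gamma\langle\Delta\theta,f_0-m_1\rangle-\langle P,q\rangle,\\
a\|\nabla m_0\|^2&=\ddt\langle m_0,q\rangle+\|q\|^2+\mu^2\langle\nabla m_0,\nabla\theta\rangle.
\end{align*}
Both differentiated quantities are bounded by $K\F$. We integrate these identities in turn, using Young's inequality and \eqref{restart}. In view of \eqref{iso}, the result is
\[
\int_t^\infty\F\le K\F(t).
\]
So $\int_t^\infty\F$ decays exponentially. By \eqref{restart}, $\F(t+1)\le K\int_t^{t+1}\F$. Hence $\F(t)\le K\exp(-2\alpha t)$ for some $\alpha>0$ independent of $n$, and this passes to the limit by lower semicontinuity. Finally, $|\Omega|e(\theta_\infty)-\io e(\theta)=\Em$. Therefore $|\bar\theta-\theta_\infty|\le K(\Em+\|\theta-\bar\theta\|)$, which completes the proof of (a).

\emph{Proof of (b).} Fix $\xi\ne0$ in the dual lattice. The determinant
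\[
\det\big(B\xi,\ A(\xi)B\xi,\ A(\xi)^2B\xi\big)
\]
is a polynomial in $\mathbb A$. The map $z\mapsto z\otimes\xi+\xi\otimes z$ is injective. So every symmetric matrix equals $A(\xi)$ for some tensor with the required symmetries. Since $B\xi\ne0$, we can choose this matrix to have $B\xi$ as a cyclic vector. The polynomial is thus nonzero, and its zero set has measure zero.

For $\mathbb A$ outside the countable union of these zero sets, $Y_j=\R^3\phi_j^\sharp$ for every $j$. Then $\Pi$ is the projection onto fields of mean zero, and $u^f=\bar u_0+t\bar v_0$.
\end{proof}

\end{document}
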